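\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Partially Wetting Thin Films in Several Dimensions:\\
Global Existence and Weak--Strong Uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The thin-film equation with a prescribed nonzero contact angle is studied on
substrates of dimension up to three, without symmetry. The wetted set and the
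film height are treated as two coordinates of one state, coupled by a support
constraint. A minimizing movement then gives global weak solutions for all data
of finite energy and all mobility exponents $0<n\le2$. For Greenspan slip and
Navier slip, every weak solution is shown to coincide with the regular solution
for as long as the latter exists.
\end{abstract}

\section{Introduction}

The subject of this article is a viscous droplet that meets a solid substrate
at a prescribed positive angle. Droplets can merge and split, so a description
for all times calls for weak solutions. These have been available since 1998
for one-dimensional substrates. For a real substrate, which has dimension two,
neither a global existence theorem nor a uniqueness principle for weak
solutions seems to be known. Both are proved here.

\subsection{A model for partial wetting}

In the lubrication approximation, the height $u\ge0$ of the film satisfies
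\begin{equation}\label{eq:tfe}
\left\{\begin{aligned}
 &\partial_tu+\Div(uv)=0,\quad v=u^{n-1}\nabla\Delta u
   &&\text{in }\{u>0\},\\
 &|\nabla u|=1 &&\text{on }\partial\{u>0\},
\end{aligned}\right.
\end{equation}
and the contact line $\partial\{u>0\}$ moves with the velocity $v$. The
boundary condition is Young's law. The exponent describes the slip at the
substrate: $n=1$ is Greenspan's condition (\cite{Gre}), and $n=2$ is Navier's.

For a \emph{zero} contact angle, weak solutions are known in one dimension
(\cite{BF}, \cite{BBD}) and in several (\cite{DGG}). For a nonzero angle, the
first existence result is due to Otto (\cite{Otto}), who treated $n=1$ by a
time discretization in the Wasserstein metric. Other exponents were considered
by Bertsch, Giacomelli and Karali (\cite{BGK}) and by Mellet (\cite{Mel}), and
contact-line friction by Chiricotto and Giacomelli (\cite{CG}). These results
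are one-dimensional. So are the well-posedness theorems of Kn\"upfer
(\cite{Kn}) and of Kn\"upfer and Masmoudi (\cite{KM}), and the recent theorem
of Taranets and Chugunova (\cite{TC}), which gives uniqueness among solutions
with a prescribed local structure at the contact points. In several dimensions,
Degtyarev (\cite{Deg}) constructed classical solutions for $n=2$, locally in
time.

\subsection{Mathematical formulation}

The substrate is a flat torus $\T$ of any size and of dimension $d\le3$. By
scaling, $\int u=1$. Throughout, $0<n\le2$.

The approach is taken from Zaal's treatment of osmotic cell swelling
(\cite{Zaal}). There, a domain and a density are two coordinates of one state,
and their only coupling is that the density lives inside the domain. The
boundary law is not imposed. It appears as a boundary term when both
coordinates are moved by the same vector field. Here the domain is the wetted
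set, described by a function $\chi$, and the energy is
\[
 \Phi(\chi,u)=\frac12\int|\nabla u|^2+\frac12\int\chi,\qquad (1-\chi)u=0 .
\]
The boundary term is now Young's law. As in \cite{Zaal}, the density need not
fill the domain. (Such pairs were also used by Weiss, \cite{Weiss}, for a
second order problem.) The energy is dissipated at the rate $\int\kappa|v|^2$,
where
\[
 \kappa:=\chi u^{2-n}\quad(n<2),\qquad \kappa:=\chi\quad(n=2).
\]
In \cite{Zaal}, uniqueness comes from geodesic convexity, which relies on
radial symmetry. The substitute found below is that $\Phi$ lies above a
suitable tangent functional at every regular droplet, up to a term of lower
order.

There are two main results. Theorem \ref{th:existence} gives a global weak
solution for every $u_0\ge0$ in $H^1$, with no hypothesis on convergence of the
energies. Theorem \ref{th:uniqueness} states that, for $n=1$ and $n=2$, regular
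solutions are unique and stable among all weak solutions.

Two limitations should be noted. After the regular solution has ceased to
exist, it is not excluded that part of the substrate is wetted by a film of
height zero, which may carry a stress. This is the counterpart of hidden
boundaries in varifold solutions of curvature flows. Also, short-time existence
in the class of regular solutions is not addressed.

In Section \ref{s:mm}, the discrete scheme is set up and a gradient estimate is
derived from Young's law. The limit is taken in Section \ref{s:weak}. Section
\ref{s:convex} is devoted to the convexity property, and Section
\ref{s:unique} to uniqueness.

\section{Construction of a minimizing movement}\label{s:mm}

\subsection{The space of droplets}

The state space is
\[
 \X:=\Big\{(\chi,u)\in L^\infty(\T;[0,1])\times H^1(\T):
 u\ge0,\ \int u=1,\ (1-\chi)u=0\Big\}.
\]
By Rellich's theorem, the constraint is closed under weak* convergence of
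$\chi$ and weak convergence of $u$. Hence the sublevels of $\Phi$ are
sequentially compact for this convergence. Note that $\chi\nabla u=\nabla u$
almost everywhere. The abbreviation $\Phi(u):=\Phi(\one_{\{u>0\}},u)$ will be
used.

Let $B$ be a smooth vector field with flow $X_\sigma$, and write
$(\nabla B)_{ij}=\partial_iB_j$. A state is transported by setting
$\chi_\sigma\circ X_\sigma=\chi$ and
$u_\sigma\circ X_\sigma=u/\det\nabla X_\sigma$, which defines a curve in $\X$.
The derivatives along the flow at $\sigma=0$ are
\begin{equation}\label{eq:material}
 \dot u=-u\Div B,\qquad
 (\nabla u)^{\displaystyle\cdot}=-(\nabla B+\Div B)\nabla u-u\nabla\Div B .
\end{equation}
By a change of variables, the derivative of $\Phi(\chi_\sigma,u_\sigma)$ is
\[
 \delta\Phi(\chi,u)[B]:=\int\frac12(\chi-|\nabla u|^2)\Div B
 -\nabla u\cdot\nabla B\,\nabla u-u\nabla u\cdot\nabla\Div B .
\]
For a smooth droplet with wetted set $\Omega=\{u>0\}$ and outer normal
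$\mathbf n$, this equals
\begin{equation}\label{eq:boundaryterm}
 -\int_\Omega u\nabla\Delta u\cdot B
 +\frac12\int_{\partial\Omega}(1-|\nabla u|^2)B\cdot\mathbf n .
\end{equation}
Thus the single relation $\int\kappa v\cdot B+\delta\Phi[B]=0$ contains both
the formula for $v$ and Young's law.

\subsection{A single time step}

Fix $\Phi_0>0$. In Sections \ref{s:mm} and \ref{s:weak}, the constants $C$
depend only on $\Phi_0$, $\T$ and $n$, unless stated otherwise.

Let $m$ be a smooth positive function. For $f$ of mean zero, set
$\|f\|_m^2:=\int m|\nabla\psi|^2$, where $\Div(m\nabla\psi)=f$. Given $\tau>0$
and a height $u^-$ of unit mass with $\Phi(u^-)\le\Phi_0$, the functional
\begin{equation}\label{eq:step}
 (\chi,u)\mapsto\Phi(\chi,u)+\frac1{2\tau}\|u-u^-\|_m^2
\end{equation}
has a minimizer in $\X$ by the direct method, and $\chi=\one_{\{u>0\}}$ for
every minimizer. Define the pressure $p$ and the dissipation $D$ by
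\[
 \Div(m\nabla p)=\frac{u-u^-}\tau,\qquad \int pu=\int|\nabla u|^2,\qquad
 D:=\int m|\nabla p|^2 .
\]
Then $p\in H^3\subset C^{1,1/2}$, and $\Phi(u)+\tau D/2\le\Phi(u^-)$. The
regularity arguments in the next lemma are adapted from Alt and Caffarelli
(\cite{AC}).

\begin{lem}\label{th:step}
The minimizer $u$ is Lipschitz. In $\{u>0\}$ it is $C^3$ and solves
$-\Delta u=p$. The upper limit of $|\nabla u|$ at $\partial\{u>0\}$ is at most
$1$. For all smooth $B$,
\begin{equation}\label{eq:EL}
 \delta\Phi(\chi,u)[B]=\int u\nabla p\cdot B .
\end{equation}
\end{lem}
\begin{proof}
In this proof, constants may depend on all data of the step. Put
$S(w):=\Phi(w)-\int pw$. Expanding the square in \eqref{eq:step} gives
$S(u)\le S(w)+C\|w-u\|_2^2$ for $w\ge0$ of unit mass. The choice $w=u_\sigma$
yields \eqref{eq:EL}.

If $w$ has mass $\mu$, then
\[
 S(w/\mu)-S(w)=(1-\mu)\int\big(|\nabla w|^2-pw\big)+O((1-\mu)^2),
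\]
and the integral vanishes for $w=u$. Hence, for $w\ge0$ in a bounded subset of
$H^1$ with $\|w-u\|_1\le\frac12$,
\begin{equation}\label{eq:free}
 S(u)\le S(w)+C\|w-u\|_2^2+C\|w-u\|_1\|w-u\|_{H^1}.
\end{equation}
Taking $w=(u-\sigma\phi)_+$ with $\phi\ge0$ and $\sigma\downarrow0$ shows that
$\Delta u\ge-C$. So $u$ is bounded, and there is a constant $A$ with
\begin{equation}\label{eq:quasi}
 \Phi(u)\le\Phi(w)+A\|w-u\|_1\qquad\text{whenever }0\le w\le\|u\|_\infty+1 .
\end{equation}
For the harmonic replacement $w$ of $u$ in a ball of radius $r$, this gives
$\int|\nabla(u-w)|^2\le Cr^d$. By the Morrey--Campanato iteration, $u$ is
H\"older continuous. In the open set $\{u>0\}$, \eqref{eq:free} gives
$-\Delta u=p$, so $u$ is $C^3$ there.

The following comparison principle holds. Let $\phi\le\|u\|_\infty+1$ be smooth
on a closed ball or annulus, with $\Delta\phi>A$ and $|\nabla\phi|\ge1$. If
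$\phi\le u$ on the boundary, then $\phi\le u$ inside. Indeed, for
$w=\max\{u,\phi\}$,
\[
 \Phi(u)-\Phi(w)=\int_{\{\phi>u\}}
 \frac12\big(|\nabla(u-\phi)|^2-\one_{\{u=0\}}\big)+(\phi-u)\Delta\phi .
\]
The first term is nonnegative, so \eqref{eq:quasi} forces $\{\phi>u\}$ to be
empty.

Now let $x_j\in\{u>0\}$ have distance $r_j\to0$ from $\{u=0\}$, and put
$u_j(x):=u(x_j+r_jx)/r_j$. Then $\Delta u_j=O(r_j)$ where $u_j>0$, and $u_j$
has a zero $y_j\in\partial B_1$. Comparison with $2^{d+1}(|x|^{-d}-2^{-d})$ on
$B_2\setminus B_{1/2}$ shows that $\inf_{B_{1/2}}u_j$ is bounded. By Harnack's
inequality and interior estimates, $|\nabla u(x_j)|$ is bounded. So $u$ is
Lipschitz.

Suppose that the upper limit $\ell$ of $|\nabla u|$ at $\partial\{u>0\}$
exceeds $1$, and choose $x_j$ with $|\nabla u(x_j)|\to\ell$. Along a
subsequence, $y_j\to y$ and $u_j\to u_\infty$ locally uniformly. The limit is
$\ell$-Lipschitz, it is harmonic in $B_1$ and where it is positive, and
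$|\nabla u_\infty(0)|=\ell$. By the strong maximum principle, $u_\infty$ is
affine on the component of $\{u_\infty>0\}$ containing $B_1$. This component is
therefore a half-space, with $y$ on its boundary. In suitable coordinates
$(x',x_d)$ centered at $y$, this means $u_\infty\ge\ell(x_d)_+$. For
$1<\ell'<\ell$ and small $\eta>0$, the function
\[
 \phi=\ell'x_d+\eta\big(d\,x_d^2-|x'|^2+\tfrac12\big)
\]
satisfies $\Delta\phi=2\eta$ and $|\nabla\phi|\ge1$ in the unit ball, and
$\phi<\ell(x_d)_+$ on its boundary. Hence $u_j\ge\phi>0$ in a fixed
neighbourhood of $y$ for large $j$. This contradicts $u_j(y_j)=0$.
\end{proof}

The inequalities of Bernis (\cite{Ber}) and Gr\"un (\cite{Gru}), which bound
the gradient by the dissipation, fail for a nonzero contact angle. Lemma
\ref{th:step} makes it possible to prove a version for the part of the gradient
that exceeds $1$.

\begin{lem}\label{th:bernis}
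Let $D_*:=\int\min\{u,1\}^2|\nabla p|^2$. Then
\begin{equation}\label{eq:bernis}
 \|\nabla u\|_6^2+\int_{\{u>0\}}\frac{\min\{(|\nabla u|^2-1)_+,1\}^2}{u^2}
 \le C(1+D_*).
\end{equation}
Moreover, if $Z'=\zeta\ge0$ with $\zeta\in C_c^\infty((0,\infty))$, then
$\|\Delta Z(u)\|_1\le C_\zeta(1+D_*)$.
\end{lem}
\begin{proof}
For $1<b\le2$, the function $G:=\min\{(|\nabla u|^2-b)_+,1\}$ has compact
support in $\{u>0\}$ by Lemma \ref{th:step}. Set
\[
 I:=\int G|\nabla^2u|^2+\frac12|\nabla G|^2,\qquad
 J:=\int\frac{G^2|\nabla u|^2}{u^2}.
\]
Integration by parts, together with $G\le1\le|\nabla u|$ on the support of $G$,
gives
\begin{gather*}
 J=\int\frac{G^2\Delta u+2G\nabla G\cdot\nabla u}{u}\le CJ^{1/2}I^{1/2},\\
 I=-\int G\nabla u\cdot\nabla\Delta u\le D_*^{1/2}(J+2\Phi_0)^{1/2}.
\end{gather*}
Hence $I+J\le C(1+D_*)$. For $b=2$, this bounds $(|\nabla u|-2)_+$ in
$H^1\subset L^6$. The second term in \eqref{eq:bernis} is bounded by letting
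$b\downarrow1$ in $J$.

Finally, let $T(p)$ be the truncation of $p$ to $[-1,1]$. Testing
$-\Delta u=p$ with $\zeta(u)T(p)$ gives $\int\zeta(u)|p|\le C_\zeta(1+D_*)$. It
remains to note that $\Delta Z(u)=\zeta'(u)|\nabla u|^2-\zeta(u)p$.
\end{proof}

\subsection{The mobility and the time steps}

Let $0<\eps<1$, let $\varphi_\eps$ be a mollifier of width $\eps^6$, and take
\[
 u^\circ:=\varphi_\eps*u^-,\qquad m:=(\eps+u^\circ)^n .
\]
Since $\int m\le C$ and $\tau D\le2\Phi_0$,
\[
 |\varphi_\eps*(u-u^-)|\le\tau\|\nabla\varphi_\eps\|_\infty\|m\nabla p\|_1
 \le C_\eps\tau^{1/2}.
\]
Fix $\tau_\eps\le\eps$ so small that the right hand side is at most $\eps^2$
for $\tau\le\tau_\eps$. For such steps,
\begin{equation}\label{eq:close}
 \|u-u^\circ\|_2\le C\eps^2 .
\end{equation}
If $\eps$ is small, then also
\begin{equation}\label{eq:good}
 D\le1/\eps\quad\Longrightarrow\quad D_*\le D .
\end{equation}
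To see this, note that $m\ge\eps^2$ gives $D_*\le\eps^{-3}$. By
\eqref{eq:bernis}, the $C^{1/2}$ seminorm of $u$ is at most $C\eps^{-3/2}$.
Hence $|u-u^\circ|\le C\eps^{3/2}\le\eps$, so that
$\min\{u,1\}^2\le u^n\le m$.

Minimality gives only half of the expected dissipation. The other half is
usually recovered with De Giorgi's interpolation, which would introduce a
second wetted set and a second pressure. This can be avoided by choosing the
step length well.

\begin{lem}\label{th:steplength}
There is $\tau'_\eps>0$, independent of $u^-$, such that for some
$\tau\in[\tau'_\eps,\tau_\eps]$ a minimizer of \eqref{eq:step} satisfies
\[
 \Phi(u)+\frac{\tau D}{1+\eps}\le\Phi(u^-)+\eps\tau .
\]
\end{lem}
\begin{proof}
Let $\omega(\tau)\in[0,\Phi_0]$ be $\Phi(u^-)$ minus the minimum of
\eqref{eq:step}. Since $\Phi(u^-)-\Phi(u)=\omega(\tau)+\tau D/2$, it suffices
to find a step with
\[
 \tau D/2\le\lambda\omega(\tau)+\eps\tau,\qquad \lambda:=1+\eps .
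\]
Using $u$ as a competitor for the step $\lambda\tau$ gives
$\omega(\lambda\tau)\ge\omega(\tau)+\frac\eps\lambda\frac{\tau D}2$. So if the
desired inequality fails at $\tau$, then
\[
 \frac{\omega(\lambda\tau)}{\lambda\tau}\ge
 \frac{\omega(\tau)}\tau+\frac{\eps^2}4 .
\]
This cannot happen for all $\tau=\lambda^{-k}\tau_\eps$, $1\le k\le N$, once
$N\eps^2/4>\Phi_0/\tau_\eps$.
\end{proof}

Starting from $u_0$ with $\Phi_0=\Phi(u_0)$, iterate the steps provided by this
lemma. Let $\chi_\eps,u_\eps,u^\circ_\eps,m_\eps,p_\eps,D_\eps$ be the
resulting piecewise constant functions of time. Then $\Phi(u_\eps(t))$ is
nonincreasing, and
\begin{equation}\label{eq:discreteenergy}
 \Phi(u_\eps(t))+\frac1{1+\eps}\int_0^tD_\eps\le\Phi(u_0)+\eps(t+1).
\end{equation}

\section{Weak solutions}\label{s:weak}

The definition keeps conservation of mass and the balance of forces as separate
relations.

\begin{defin}\label{def:weak}
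A measurable curve $t\mapsto(\chi(t),u(t))\in\X$ with
\[
 u\in C([0,\infty);L^2)\cap L^2_{loc}([0,\infty);W^{1,6}),\qquad u(0)=u_0,
\]
is a \emph{weak solution} if there are a measurable vector field $v$ and a
locally integrable field $M$ of positive semidefinite matrices, vanishing
outside $\{u=0,\chi>0\}$, such that
\begin{itemize}
\item $\partial_tu+\Div(uv)=0$ in the sense of distributions;
\item for almost every $t$ and all smooth $B$,
\begin{equation}\label{eq:force}
 \int\kappa v\cdot B+\delta\Phi(\chi,u)[B]
 =\int M:\nabla B+\frac12\tr M\Div B;
\end{equation}
\item for almost every $t$,
\begin{equation}\label{eq:energy}
 \Phi(\chi(t),u(t))+\frac12\int\tr M(t)+\int_0^t\!\!\int\kappa|v|^2
 \le\Phi(u_0).
\end{equation}
\end{itemize}
\end{defin}

The field $M$ is the stress of the film of height zero mentioned in the
introduction. It is absent when $\chi=\one_{\{u>0\}}$. Young's law is recovered
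wherever the film borders on dry substrate.

\begin{lem}
Let $t$ be a time at which \eqref{eq:force} holds. Suppose that, in some open
set, $\{u>0\}$ is one side of a $C^1$ hypersurface, $u$ is $C^1$ up to this
hypersurface, and $\chi=0$ on the other side. Then $|\nabla u|=1$ on the
hypersurface.
\end{lem}
\begin{proof}
In this open set, $M=0$. Since $\kappa v\in L^1$, almost every point $x_0$ of
the hypersurface satisfies $r^{1-d}\int_{B_r(x_0)}|\kappa v|\to0$. Blowing up
\eqref{eq:force} at $x_0$ gives
$\delta\Phi(\one_{\{x_d>0\}},\theta(x_d)_+)[B]=0$ for compactly supported $B$,
where $\theta=|\nabla u(x_0)|$. By \eqref{eq:boundaryterm}, $\theta=1$.
\end{proof}

\begin{thm}\label{th:existence}
Let $d\le3$ and $0<n\le2$, and let $u_0\in H^1(\T)$ be nonnegative with unit
mass. Every sequence $\eps\to0$ has a subsequence along which
$(\chi_\eps,u_\eps)$ converges to a weak solution starting from $u_0$. For
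almost every $t$, this solution belongs to $H^3_{loc}$ of the open set
$\{u(t)>0\}$, and $v=u^{n-1}\nabla\Delta u$ there. Its contact angle is at most
$1$, in the sense that
\begin{equation}\label{eq:limitbound}
 \int_0^T\Big(\|\nabla u\|_6^2
 +\int_{\{u>0\}}\frac{\min\{(|\nabla u|^2-1)_+,1\}^2}{u^2}\Big)\le C(1+T).
\end{equation}
\end{thm}
\begin{proof}
All limits are taken along subsequences and on bounded time intervals. The
functions $u_\eps(t)$ are bounded in $H^1$, and the fluxes $m_\eps\nabla p_\eps$
are bounded in $L^2_tL^1_x$. By the Arzel\`a--Ascoli argument, $u_\eps\to u$ in
$L^2$, uniformly in time, and $u$ is continuous in $L^2$. Let $\chi$ be the
weak* limit of $\chi_\eps$. Then $(1-\chi)u=0$.

Consider the gradients first. The times with $D_\eps>N$ have measure $O(1/N)$,
and so contribute $O(1/N)$ to $\iint|\nabla u_\eps|^2$. At all other times,
\eqref{eq:good} and Lemma \ref{th:bernis} give bounds that are uniform in small
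$\eps$. Hence $|\nabla u_\eps|^2$ is equi-integrable, and
\[
 \nabla u_\eps\otimes\nabla u_\eps\rightharpoonup\nabla u\otimes\nabla u+M
 \quad\text{in }L^1,\qquad M\ge0 .
\]
At the times with $D_\eps\le N$, the functions $Z(u_\eps(t))$ lie in a compact
subset of $W^{1,1}$, because their Laplacians are bounded in $L^1$. As $N$ is
arbitrary, $\nabla Z(u_\eps)\to\nabla Z(u)$ in measure. Therefore
$\nabla u_\eps\to\nabla u$ in measure on $\{u>0\}$. On $\{\chi=0\}$, the
functions $\chi_\eps$, and hence $\nabla u_\eps$, tend to zero in measure. So
$M$ vanishes on both sets. The bound \eqref{eq:limitbound} follows from
\eqref{eq:bernis} and \eqref{eq:good} by lower semicontinuity.

Next, consider the velocity. Let $j$ be the weak $L^2$ limit of
$j_\eps:=-m_\eps^{1/2}\nabla p_\eps$. By \eqref{eq:close},
$m_\eps^{1/2}\to u^{n/2}$ in $L^2$, so that
$\partial_tu+\Div(u^{n/2}j)=0$. The force is
$-u_\eps\nabla p_\eps=c_\eps j_\eps$, with $c_\eps:=u_\eps m_\eps^{-1/2}$.
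Distinguishing whether or not $u_\eps\le\eps+u^\circ_\eps$, one finds
\[
 0\le c_\eps\le\kappa_\eps^{1/2}+|u_\eps-u^\circ_\eps|/\eps,
\]
where $\kappa_\eps$ is formed from $(\chi_\eps,u_\eps)$. The last term tends to
zero in $L^2$ by \eqref{eq:close}, and $\kappa_\eps\rightharpoonup\kappa$ in
$L^1$. Thus $c_\eps^2$ is equi-integrable, and $c_\eps j_\eps$ has a weak $L^1$
limit $f$. For bounded vector fields $\phi$,
\[
 \Big(\int_0^t\!\!\int f\cdot\phi\Big)^2\le
 \Big(\int_0^t\!\!\int\kappa|\phi|^2\Big)\liminf_{\eps\to0}\int_0^tD_\eps .
\]
By Riesz' theorem, $f=\kappa v$ with
$\int_0^t\!\int\kappa|v|^2\le\liminf\int_0^tD_\eps$. On $\{u>0\}$, one has
$c_\eps\to u^{1-n/2}$ in $L^2$, whence $uv=u^{n/2}j$. This gives the continuity
equation.

Passing to the limit in \eqref{eq:EL} gives \eqref{eq:force}. By Helly's
theorem, the monotone functions $\Phi(u_\eps(t))$ converge pointwise, and their
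limit is $\Phi(\chi,u)+\frac12\int\tr M$ almost everywhere. So
\eqref{eq:discreteenergy} gives \eqref{eq:energy}.

Finally, for almost every $t$, Fatou's lemma gives a subsequence along which
$D_\eps(t)$ is bounded. Along it, $u_\eps(t)\to u(t)$ uniformly, and
$\nabla\Delta u_\eps(t)$ is bounded in $L^2_{loc}(\{u(t)>0\})$. Hence
$u(t)\in H^3_{loc}$ on this set. Since $\chi=1$ and $M=0$ there,
\eqref{eq:force} gives $\kappa v=u\nabla\Delta u$.
\end{proof}

\section{Regular solutions and convexity}\label{s:convex}

From now on, $n=1$ or $n=2$.

\subsection{Regular solutions}

For Navier slip, a moving droplet cannot be smooth up to the contact line.
Since $v=u\nabla\Delta u$ is nonzero there, the height contains a term
$s^2\log s$, where $s$ is the distance to the contact line. The following class
allows for such terms, which are familiar from the one-dimensional theory
(\cite{Kn}).

\begin{defin}
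Let $\Omega(t)$, $0\le t\le T$, be a smoothly varying family of smooth open
sets. Let $s(x,t)$ be the signed distance to $\partial\Omega(t)$, positive
inside, and let $\Gamma:=\{s=0\}$. A function $\bar u$ of unit mass is a
\emph{regular solution} if
\begin{itemize}
\item it vanishes on $\{s\le0\}$;
\item on $\{s>0\}$ it is smooth and positive, and
$\partial_t\bar u+\Div(\bar u^n\nabla\Delta\bar u)=0$;
\item $\bar u=sF(x,t,s\log s)$ for small $s>0$, where $F$ is smooth and
$F(x,t,0)=1$ on $\Gamma$. If $n=1$, then $F$ is independent of its last
argument.
\end{itemize}
Its wetted set is described by $\bar\chi:=\one_{\{s>0\}}$.
\end{defin}

Fix a regular solution. Constants may now depend on it, and the argument $t$
will often be omitted.

Let $\cP$ be the class of functions that are smooth off $\Gamma$ and have the
following form near $\Gamma$: for each $N$, they are the sum of a $C^N$
function and finitely many terms $c(x,t)s^k\log^j|s|$, with $c$ smooth,
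$k\in\mathbb Z$ and $j\ge0$. This class is closed under products and
derivatives. By Taylor's theorem, each of its elements has an asymptotic
expansion in the monomials $s^k\log^j|s|$, which may be differentiated term by
term. The coefficients are the same on both sides of $\Gamma$. In particular,
\begin{equation}\label{eq:twosided}
 f\in\cP,\quad f=O(s^\mu)\text{ for }s>0
 \quad\Longrightarrow\quad f=O(|s|^\mu)\text{ for }s<0 .
\end{equation}

Extend $\bar u|_{\{s>0\}}$ to a function $\hat u\in\cP$ that equals
$sF(x,t,s\log|s|)$ near $\Gamma$ and is negative on $\{s<0\}$. Let $a(x,t)$ be
smooth and equal, near $\Gamma$, to the derivative of $F$ in its last argument
at $(x,t,0)$. For $n=1$, take $a=0$. Let $g(z)$ be $z^2\log|z|$ times a cutoff
function that equals $1$ near zero, with support so small that
$|ag'|\le\frac12$. Define
\[
 U:=\hat u-ag(\hat u),\qquad V:=\hat u^{n-1}\nabla\Delta\hat u,\qquad
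 h:=\tfrac12(1-|\nabla U|^2).
\]
These functions belong to $\cP$. Moreover, $U$, $\hat u$ and $s$ have the same
sign and comparable size.

\begin{lem}\label{th:regular}
Let $L:=1+|\log|U||$. The function $U$ is $C^2$ in $(x,t)$, and its third
derivatives are $O(L^2)$. The functions $V$ and $\Div V$ are continuous, and
for some $k$,
\begin{gather}
 |\nabla V|\le CL,\qquad
 |\nabla\Div V|+|U|\big(|\nabla^2V|+|\nabla^2\Div V|\big)\le CL^k,
 \label{eq:Vbounds}\\
 |h|+|\partial_th+V\cdot\nabla h|\le C|U| .\label{eq:hbounds}
\end{gather}
\end{lem}
\begin{proof}
By the choice of $a$,
\[
 U=sF(x,t,0)+O(|s|^3L^2).
\]
This proves the claim about $U$. It also shows that $h$ is the sum of a smooth
function vanishing on $\Gamma$ and a term $O(s^2L^2)$.

Let $V'$ be the part of $V$ orthogonal to $\nabla s$. If $n=1$, then $V$ is
smooth. If $n=2$, then $\Delta\hat u$ is the sum of $2a\log|s|$, a smooth
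function and a term $O(|s|L^2)$. Hence $V$ is continuous and $V'=O(|s|L)$.

In both cases, put $c:=\partial_ts+V\cdot\nabla s$ and
$\partial_s:=\nabla s\cdot\nabla$. Then
$\partial_t+V\cdot\nabla=c\,\partial_s+\mathcal T$, where $\mathcal T$ is a
bounded vector field with $\mathcal Ts=0$. Moreover,
$\Div V=\partial_sc+O(1)$ and $\mathcal T\hat u=O(s^2L)$. For $s>0$, the
equation for $\bar u$ therefore reads $\partial_s(c\hat u)=O(s)$. It follows
that $c=O(s)$, on both sides of $\Gamma$ by \eqref{eq:twosided}.

Thus the expansion of $V\cdot\nabla s$ has no logarithms at the orders $s^0$
and $s^1$. Differentiating the expansions gives the continuity of $\Div V$ and
\eqref{eq:Vbounds}. Finally, \eqref{eq:hbounds} follows from $c=O(s)$ and
$\mathcal Th=O(s)$.
\end{proof}

\subsection{The relative energy}

The slope of another film will be compared with a vector field that depends on
the height $z\ge0$ of that film:
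\[
 \xi(x,t,z):=\frac{\nabla U+g(z)\nabla a}{1-ag'(z)} .
\]
This field is bounded, and $\xi(x,\bar u)=\nabla\bar u$ on $\{U>0\}$. Fields of
this kind are classical in the theory of calibrations (\cite{ABD}), and a
comparison at equal heights is also used in \cite{TC}. The purpose here is to
move the logarithmic singularity from the position to the height. Set
\[
 \Xi:=\int_0^z\xi,\qquad
 \Psi:=\tfrac12(|\nabla U|^2-|\xi|^2)-\Div_x\Xi,\qquad
 P:=\partial_z\Psi=-\xi\cdot\partial_z\xi-\Div_x\xi .
\]
Then $P(x,\bar u)=-\Delta\bar u$ on $\{U>0\}$, so that $\int\Psi(x,u)$ is
tangent to $\Phi$ at $\bar u$.

For $(\chi,u)\in\X$, write $e:=\nabla u-\xi(x,u)$. Expanding the square and
using $\xi(x,0)=\nabla U$ gives
\begin{equation}\label{eq:calibration}
 \tfrac12|\nabla u|^2+\tfrac12\chi-\Psi(x,u)-\Div[\Xi(x,u)]
 =\chi\big(\tfrac12|e|^2+h\big).
\end{equation}
Given also an integrable matrix field $M\ge0$, the \emph{relative energy} is
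\begin{align*}
 \cH&:=\Phi(\chi,u)+\frac12\int\tr M-\int\Psi(x,u)-\int\bar\chi h\\
 &\phantom{:}=\frac12\int\big(\chi|e|^2+\tr M\big)+\int(\chi-\bar\chi)h .
\end{align*}
The last term has no sign. It will be compared with
\[
 \cN:=\int\chi|e|^2+\tr M+|U||\chi-\bar\chi|,\qquad \cL:=\int(u-\bar u)^2 .
\]
Clearly $|\cH|\le C\cN$. The next lemma contains the convexity property
announced in the introduction.

\begin{lem}\label{th:coercive}
There is $\Lambda>0$ such that, for all states with $u\in W^{1,6}$,
\begin{gather}
 \int\frac{(u-\bar u)^2}{|U|^{1/2}}+\int_{\{U<0\}}u\le C(\cN+\cL),
 \label{eq:hardy}\\
 \cN+\cL\le C(\cH+\Lambda\cL).\label{eq:coercive}
\end{gather}
\end{lem}
\begin{proof}
Put $u^\flat:=u-ag(u)$ and $w:=u^\flat-U$. The map $z\mapsto z-ag(z)$ has
derivative in $[\frac12,\frac32]$ and sends $\bar u$ to $U_+$. Hence
$|u^\flat-U_+|$ is comparable to $|u-\bar u|$. Also,
$\nabla w=(1-ag'(u))e$. Consider
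\[
 Q:=w^2-U_-^2=(u^\flat-U_+)^2+2u^\flat U_-\ge0 .
\]
Where $\chi<1$, one has $w=-U$ and $\nabla w=-\nabla U$ almost everywhere.
Therefore
\begin{equation}\label{eq:gradQ}
 \nabla Q=2\chi w\nabla w+2|U||\chi-\bar\chi|\nabla U .
\end{equation}
Furthermore,
\[
 \chi w^2\le C(u-\bar u)^2+2U^2|\chi-\bar\chi|,\qquad
 \int Q\le C\cL+C(\cL\cN)^{1/2}.
\]
In particular, $\|Q\|_{W^{1,1}}\le C(\cN+\cL)$.

Since $|\nabla U|=1$ on $\Gamma$, the bounded field $|U|^{-1/2}U\nabla U$ has
divergence at least $c|U|^{-1/2}-C$. Testing it with $Q$ bounds the first term
in \eqref{eq:hardy}. For the second term, use $1\le C(|\nabla U|^2+|U|)$ and
\[
 \int_{\{U<0\}}u|\nabla U|^2=\int U_-(\nabla U\cdot\nabla u+u\Delta U)
 \le C\int\chi U_-(1+|e|)+C\int Q .
\]

For \eqref{eq:coercive}, let $r>0$ be small. Test \eqref{eq:gradQ} with
$\phi(U/r)\nabla U$, where $\phi$ is a cutoff equal to $1$ on $[-1,1]$ and
supported in $[-2,2]$. This gives
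\[
 \int_{\{|U|\le r\}}|U||\chi-\bar\chi|
 \le C_r\int Q+C\cN^{1/2}(\cL+r\cN)^{1/2}.
\]
Together with $(1-\chi)\bar u^2\le(u-\bar u)^2$ on $\{U>r\}$, it follows that
\begin{equation}\label{eq:near}
 \int_{\{U\ge-r\}}|U||\chi-\bar\chi|\le Cr^{1/2}\cN+C_r\cL .
\end{equation}
Next, let $\psi$ be a cutoff equal to $1$ on $\{U\le-r\}$ and to $0$ on
$\{U\ge-r/2\}$. For every $\eta>0$,
\[
 |\Psi(x,u)|+|\Xi(x,u)|\le C(u^{1/2}+u)\le\eta\chi+C_\eta u^2 .
\]
Also, $|\nabla u|^2+\chi\ge c\chi(|e|^2+|U|)$ and
$\int_{\{U\le-r/2\}}\chi\le2\cN/r$. Multiply \eqref{eq:calibration} by $\psi$,
integrate by parts, and take $\eta$ small depending on $r$. The result is
\[
 \int\psi\chi\big(\tfrac12|e|^2+h\big)\ge
 c\int\psi\chi(|e|^2+|U|)-r^{1/2}\cN-C_r\cL .
\]
In the part of $\cH$ with weight $1-\psi$, use $|h|\le C|U|$ and
\eqref{eq:near}. Altogether,
$\cH\ge(c-Cr^{1/2})\cN-C_r\cL$, with $c$ and $C$ independent of $r$. It remains
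to fix $r$ small.
\end{proof}

All error terms in the next section vanish on the graph of $\bar u$. They are
controlled by the following lemma.

\begin{lem}\label{th:graph}
Let $f(x,t,z)$ be continuous in $z\ge0$, with $f(\cdot,\cdot,0)\in\cP$. Suppose
that
\[
 |\partial_zf|\le C|U|^{-1/8}(1+z^{-1/8}),\qquad
 f(x,\bar u)=0\text{ on }\{U>0\}.
\]
Then $\int\chi|f(x,u)|^2\le C(\cN+\cL)$ for all states with $u\in W^{1,6}$.
\end{lem}
\begin{proof}
On $\{U>0\}$, integration from $\bar u$ gives
$|f(x,z)|\le C|U|^{-1/4}|z-\bar u|$. In particular,
$|f(x,0)|\le C|U|^{3/4}$ there, and hence everywhere by \eqref{eq:twosided}. On
$\{U<0\}$, integration from $0$ then gives
\[
 |f(x,z)|^2\le C|U|^{3/2}+C|U|^{-1/4}(z^2+z^{7/4})
 \le C|U|+C|U|^{-1/2}z^2 .
\]
Now apply \eqref{eq:hardy}.
\end{proof}

\section{Uniqueness and stability}\label{s:unique}

Let $(\chi,u)$ be any weak solution. The evolution of $\cH$ will be computed as
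in the relative energy method; see \cite{GLT} for capillary fluids, and
\cite{BDS}, \cite{HL} for solutions with defects. Let
\[
 \gamma:=z^{n-1}\partial_zP,\qquad \beta:=-z^{n-1}\nabla_xP-\gamma\xi,\qquad
 W:=\beta(x,u)-\gamma(x,u)e .
\]
For $n=1$, this means $\gamma=0$ and $W=V$. For $n=2$, the function $\gamma$ is
bounded and continuous up to $z=0$, because $zg'''(z)=2$ near zero. In both
cases, $\kappa W=-u\nabla[P(x,u)]$ on $\{u>0\}$, and $\kappa W=0$ elsewhere.
For a vector field $B$, let
\[
 \rho_B:=\partial_t\xi+(B\cdot\nabla_x)\xi-z\Div B\,\partial_z\xi
 +(\nabla B+\Div B)\xi+z\nabla\Div B .
\]

\begin{lem}\label{th:relative}
There is an integrable function $G$ such that $\cH(t)\le\cH(0)+\int_0^tG$ for
almost every $t\in[0,T]$. Here $\cH(0)$ is formed from
$(\one_{\{u_0>0\}},u_0)$ with $M=0$. For almost every $t$ and every smooth $B$,
\begin{equation}\label{eq:G}\begin{split}
 G={}&-\int\kappa(v-B)\cdot(v-W)
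 -\int(\chi\,e\otimes e+M):\big(\nabla B+\tfrac12\Div B\,\mathrm{Id}\big)\\
 &-\int\chi\,e\cdot\rho_B(x,u)
 +\int(\chi-\bar\chi)\big(\partial_th+\Div(hB)\big).
\end{split}\end{equation}
\end{lem}
\begin{proof}
The continuity equation implies the chain rule
\begin{equation}\label{eq:chain}
 \frac d{dt}\int\Psi(x,t,u)=\int\partial_t\Psi-\int\kappa v\cdot W .
\end{equation}
For a smooth $\Psi$ that is affine in $z$ for large $z$, this follows by
mollification, since $uv\in L^2_tL^{3/2}_x$ and $u\in L^2_tW^{1,3}_x$. Apply
this case with $U$ mollified and $z$ replaced by $z+\eta$. Both approximations
can be removed, because $U\in W^{3,q}$ for all finite $q$, while
$z\partial_zP$ is bounded and $z|\nabla_xP|\le C(1+z)L^2$.

Since $h=0$ on $\Gamma$, also
$\frac d{dt}\int\bar\chi h=\int\bar\chi\,\partial_th$ and
$\int\bar\chi\Div(hB)=0$. In view of \eqref{eq:energy}, one can take
\begin{equation}\label{eq:Gdef}
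 G:=-\int\kappa|v|^2+\int\kappa v\cdot W-\int\partial_t\Psi
 -\int\bar\chi\,\partial_th .
\end{equation}

Now fix $t$ and transport $(\chi(t),u(t))$ along $B$. Integrate
\eqref{eq:calibration} for $(\chi_\sigma,u_\sigma)$, with coefficients taken at
time $t+\sigma$, and differentiate at $\sigma=0$. On the left, use
\eqref{eq:chain} with $B$ in place of $v$. On the right, change variables and
use \eqref{eq:material}, which gives
$\dot e=-(\nabla B+\Div B)e-\rho_B$. This yields
\begin{multline*}
 \delta\Phi(\chi,u)[B]-\int\partial_t\Psi+\int\kappa B\cdot W\\
 =\int\chi\Big(-e\cdot\nabla B\,e-\tfrac12|e|^2\Div B-e\cdot\rho_B
 +\partial_th+\Div(hB)\Big).
\end{multline*}
Eliminating $\int\partial_t\Psi$ from \eqref{eq:Gdef}, and then $\delta\Phi$ by
means of \eqref{eq:force}, gives \eqref{eq:G}.
\end{proof}

One would like to take $B=V$. For Navier slip and $d\ge2$ this is not possible,
because the tangential velocity behaves like $s\log s$ and is not Lipschitz.
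However, no time derivative of $B$ occurs in \eqref{eq:G}. Hence $V$ can be
mollified at a scale adapted to the current error, which leads to an argument
like that of Yudovich (\cite{Yud}). Define
\[
 \mathcal E(t):=\|u-\bar u\|_{H^1}^2+\|\chi-\bar\chi\|_1+\int\tr M,
\]
with the same convention at $t=0$ as in Lemma \ref{th:relative}.

\begin{thm}\label{th:uniqueness}
Let $d\le3$ and $n\in\{1,2\}$. Let $\bar u$ be a regular solution on $[0,T]$,
and let $(\chi,u)$ be a weak solution with $\mathcal E(0)\le1$. Then
\[
 \mathcal E(t)\le K\,\mathcal E(0)^\vartheta
 \qquad\text{for almost every }t\in[0,T],
\]
where $K,\vartheta>0$ depend only on $\bar u$ and on an upper bound for
$\int_0^T\|u\|_\infty^2$. In particular, if $u_0=\bar u(0)$, then $u=\bar u$,
$\chi=\one_{\{\bar u>0\}}$ and $M=0$ almost everywhere on $[0,T]$.
\end{thm}
\begin{proof}
Put $Y:=\cH+\Lambda\cL$ and $\Theta(t):=1+\|u(t)\|_\infty^2$. By Lemma
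\ref{th:coercive}, $Y$ is comparable to $\cN+\cL$ for almost every $t$. The
function $\Theta$ is integrable, since $W^{1,6}\subset L^\infty$.

Lemma \ref{th:graph} applies to $\beta-V$ and to $\rho_V$. Indeed, the first
vanishes on the graph of $\bar u$ because $P(x,\bar u)=-\Delta\bar u$. For the
second, apply $\partial_t+V\cdot\nabla$ to $\nabla\bar u=\xi(x,t,\bar u)$ and
use $\partial_t\bar u+\Div(\bar uV)=0$. At $z=0$, both belong to $\cP$. By Lemma
\ref{th:regular} and the form of $g$, their $z$-derivatives are bounded by
products of powers of $L$ and of $1+(\log z)_-$.

For $0<\delta\le\frac12$, let $B$ be the spatial mollification of $V$ at scale
$\delta$. Treating the layer $\{|U|\le C\delta\}$ and its complement
separately, \eqref{eq:Vbounds} gives
\begin{gather*}
 \|\nabla B\|_\infty\le C|\log\delta|,\\
 \|B-V\|_\infty+\|\nabla(B-V)\|_2^2+\|\nabla\Div(B-V)\|_2^2\le C\delta^{1/2}.
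\end{gather*}
Consequently,
\[
 \int\kappa|W-B|^2+\int\chi|\rho_B(x,u)|^2\le CY+C\Theta\delta^{1/2}.
\]
By \eqref{eq:hbounds}, the last integral in \eqref{eq:G} is at most
$C|\log\delta|Y+C\delta^{1/2}$. Young's inequality now gives
\begin{equation}\label{eq:Gbound}
 G\le-\frac14\int\kappa|v-V|^2+C|\log\delta|\,Y+C\Theta\delta^{1/2}.
\end{equation}

Next, the two continuity equations give
\[
 \frac{d\cL}{dt}=2\int u(v-V)\cdot\nabla(u-\bar u)-\int(u-\bar u)^2\Div V .
\]
Moreover,
\begin{equation}\label{eq:graddiff}
 \nabla(u-\bar u)=\chi e+(\chi-\bar\chi)\xi(x,u)
 +\bar\chi\big(\xi(x,u)-\xi(x,\bar u)\big).
\end{equation}
The last term is bounded by $C|U|^{-1/4}|u-\bar u|$. Where $u>0$, the middle
term is bounded and supported in $\{U\le0\}$. So \eqref{eq:hardy} gives
$\int u^n|\nabla(u-\bar u)|^2\le C\Theta Y$. Since $u^2=\kappa u^n$, it follows
that
\[
 \Lambda\frac{d\cL}{dt}\le\frac14\int\kappa|v-V|^2+C\Theta Y .
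\]
Add this to \eqref{eq:Gbound}. At each time, choose
$\delta=\min\{Y^2,\frac12\}$, or let $\delta\downarrow0$ if $Y=0$. The result
is
\[
 Y(t)\le C(\cN+\cL)(0)+C\int_0^t\Theta\,Y\log(2+1/Y)
\]
for almost every $t$. By Osgood's lemma, $Y(t)$ is bounded by a constant times
a positive power of $(\cN+\cL)(0)$, and it vanishes if $(\cN+\cL)(0)=0$.

It remains to compare $Y$ with $\mathcal E$. Since $\{|U|<r\}$ has measure at
most $Cr$, one has $\|\chi-\bar\chi\|_1\le C\cN^{1/2}$. Also, $\xi$ is
$\frac12$-H\"older continuous in $z$. Hence \eqref{eq:graddiff} gives both
$\mathcal E\le C(Y+Y^{1/2})$ and $(\cN+\cL)(0)\le C\mathcal E(0)^{1/2}$.
\end{proof}

\begin{rem}
For the solutions of Theorem \ref{th:existence}, the constants $K$ and
$\vartheta$ depend only on $\bar u$, by \eqref{eq:limitbound}. If
$u_0=\bar u(0)$, the two theorems show that the whole family
$(\chi_\eps,u_\eps)$ converges to $(\bar\chi,\bar u)$ on $[0,T]$. The
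convergence is strong in $L^1\times L^2_tH^1_x$, because $\bar\chi$ is a
characteristic function and $M=0$.
\end{rem}

\begin{rem}
A finite sum of caps $(R_i^2-|x-x_i|^2)_+/(2R_i)$ with disjoint supports and
total mass one is a stationary regular solution. It is therefore the only weak
solution with this initial value, for all time. In particular, Definition
\ref{def:weak} excludes the spreading solutions with zero contact angle that
start from the same data (\cite{BBD}, \cite{DGG}).
\end{rem}

\begin{thebibliography}{99}\small

\bibitem{ABD} G. Alberti, G. Bouchitt\'e, G. Dal Maso, The calibration method
for the Mumford--Shah functional and free-discontinuity problems,
\emph{Calc. Var. PDE} 16 (2003).

\bibitem{AC} H. W. Alt, L. A. Caffarelli, Existence and regularity for a
minimum problem with free boundary, \emph{J. Reine Angew. Math.} 325 (1981).

\bibitem{BBD} E. Beretta, M. Bertsch, R. Dal Passo, Nonnegative solutions of a
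fourth-order nonlinear degenerate parabolic equation, \emph{Arch. Ration. Mech.
Anal.} 129 (1995).

\bibitem{Ber} F. Bernis, Integral inequalities with applications to nonlinear
degenerate parabolic equations, in \emph{Nonlinear Problems in Applied
Mathematics}, SIAM, 1996.

\bibitem{BF} F. Bernis, A. Friedman, Higher order nonlinear degenerate
parabolic equations, \emph{J. Differential Equations} 83 (1990).

\bibitem{BGK} M. Bertsch, L. Giacomelli, G. Karali, Thin-film equations with
``partial wetting'' energy: existence of weak solutions, \emph{Phys. D} 209
(2005).

\bibitem{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi, Weak-strong
uniqueness for measure-valued solutions, \emph{Comm. Math. Phys.} 305 (2011).

\bibitem{CG} M. Chiricotto, L. Giacomelli, Weak solutions to thin-film
equations with contact-line friction, \emph{Interfaces Free Bound.} 19 (2017).

\bibitem{DGG} R. Dal Passo, H. Garcke, G. Gr\"un, On a fourth-order degenerate
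parabolic equation: global entropy estimates, existence, and qualitative
behavior of solutions, \emph{SIAM J. Math. Anal.} 29 (1998).

\bibitem{Deg} S. P. Degtyarev, Classical solvability of the multidimensional
free boundary problem for the thin film equation in the case of partial
wetting, arXiv:1509.07974.

\bibitem{GLT} J. Giesselmann, C. Lattanzio, A. E. Tzavaras, Relative energy for
the Korteweg theory and related Hamiltonian flows in gas dynamics, \emph{Arch.
Ration. Mech. Anal.} 223 (2017).

\bibitem{Gre} H. P. Greenspan, On the motion of a small viscous droplet that
wets a surface, \emph{J. Fluid Mech.} 84 (1978).

\bibitem{Gru} G. Gr\"un, On Bernis' interpolation inequalities in multiple
space dimensions, \emph{Z. Anal. Anwendungen} 20 (2001).

\bibitem{HL} S. Hensel, T. Laux, A new varifold solution concept for mean
curvature flow: convergence of the Allen--Cahn equation and weak-strong
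uniqueness, arXiv:2109.04233.

\bibitem{Kn} H. Kn\"upfer, Well-posedness for the Navier slip thin-film
equation in the case of partial wetting, \emph{Comm. Pure Appl. Math.} 64
(2011).

\bibitem{KM} H. Kn\"upfer, N. Masmoudi, Darcy's flow with prescribed contact
angle: well-posedness and lubrication approximation, \emph{Arch. Ration. Mech.
Anal.} 218 (2015).

\bibitem{Mel} A. Mellet, The thin film equation with non-zero contact angle: a
singular perturbation approach, \emph{Comm. PDE} 40 (2015).

\bibitem{Otto} F. Otto, Lubrication approximation with prescribed nonzero
contact angle, \emph{Comm. PDE} 23 (1998).

\bibitem{TC} R. Taranets, M. Chugunova, Contact-point behaviour and uniqueness
of weak solutions to the thin-film equation, arXiv:2612.00506.

\bibitem{Weiss} G. S. Weiss, A singular limit arising in combustion theory:
fine properties of the free boundary, \emph{Calc. Var. PDE} 17 (2003).

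\bibitem{Yud} V. I. Yudovich, Non-stationary flow of an ideal incompressible
liquid, \emph{USSR Comput. Math. Math. Phys.} 3 (1963).

\bibitem{Zaal} M. Zaal, Cell swelling by osmosis: a variational approach,
\emph{Interfaces Free Bound.} 14 (2012).

\end{thebibliography}

\end{document}
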